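# Every Peano continuum is self-similar: a solution of Hata's problem with the optimal number of maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Peano continuum is a topological self-similar set, answering a question that goes back to Hata (1985). Two maps suffice, with exactly one exception: the circle, which needs three. Consequently, the connected topological self-similar sets are precisely the Peano continua.

## 1. The problem and the result

Let $X$ be a nonempty compact metric space. For continuous maps $f_1,\dots,f_N:X\to X$ and a word $w=i_1\cdots i_k$, put $f_w=f_{i_1}\circ\cdots\circ f_{i_k}$. Call $(f_1,\dots,f_N)$ a *fractal system* if
$$
X=\bigcup_{i=1}^N f_i(X)\qquad\text{and}\qquad \lim_{k\to\infty}\ \max_{|w|=k}\operatorname{diam}f_w(X)=0 .
$$
These conditions do not depend on the compatible metric. A space admitting a fractal system is a *topological fractal*. By Lemma 1 below, this is the same as a topological self-similar set in Kameyama's sense [Ka].

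Cipriani, Guido, Isola and Sauvageot [CGIS] construct such spaces from "similarity schemes". The basic question behind all these notions is **which spaces are self-similar**.

Hata [H] proved that a connected attractor of finitely many weak contractions is locally connected. It is therefore a *Peano continuum*, that is, a compact, connected, locally connected metrizable space. The converse, in the topological form studied in [N, KV], is known as Hata's problem.

> **Hata's problem.** Is every Peano continuum a topological fractal?

### Previous results

- Banach contractions do not suffice. Banakh and Nowak [BN] found a one-dimensional Peano continuum that is not homeomorphic to any attractor of finitely many Banach contractions. Nowak and Szarek [NS] showed that it is nevertheless a topological fractal.
- The answer is positive for Peano continua containing a free arc (Dumitru [D]; see also [N]). More generally, it is positive for those containing a "self regenerating fractal" with nonempty interior (Nowak [N]).
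- Karasová and Vejnar [KV] gave a positive answer for Peano continua with uncountably many local cut points. They also studied the number of maps required.

These are the strongest results I know of. The literature is cited from memory. Each positive result requires a special local structure in $X$, and the following theorem requires none.

### The new result

**Theorem.** *Let $X$ be a Peano continuum with more than one point.*

1. *If $X$ is not homeomorphic to a circle, it has a fractal system of two maps. Equivalently, there are a compatible metric $D$ and maps $f_1,f_2:X\to X$ with*
$$
X=f_1(X)\cup f_2(X),\qquad D(f_i(x),f_i(y))<D(x,y)\quad\text{for } x\ne y,\ i=1,2.
$$
2. *The circle has a fractal system of three maps, but none of two.*

One map never suffices, since it would be onto. So the theorem determines the least number of maps for every Peano continuum.

**Corollary.** *For a nonempty connected compact Hausdorff space $X$, the following are equivalent:*

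- (a) *$X$ is metrizable and locally connected;*
- (b) *$X$ is a topological self-similar set in Kameyama's sense;*
- (c) *$X$ is homeomorphic to the limit space of a fully injective similarity scheme of [CGIS] with finite alphabet.*

The maps in the theorem cannot be required to be Banach contractions, by [BN]. Nor can they be required to be injective, since no sphere embeds in a proper subset of itself.

### Idea of the proof

Factoring the maps through a simpler space, such as an interval, is an idea from the earlier work cited above. Here we take $f_i=g_i\circ h$, where $h$ maps $X$ onto a tree $T$ and the maps $g_i:T\to X$ together cover $X$. The tree is grown simultaneously with the maps.

To let the $g_i$ reach more of $X$, we add twigs to $T$. But making $h$ cover a new twig stretches a region of $X$, and this region must then be reached in turn. Two observations make the process converge.

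First, a twig of length $2a$ can be realized so that every point of the stretched region is within about $a$ of one of two marked points. Once the marked points are covered, the remaining work is at a smaller scale.

Second, the marked points of arbitrarily many new twigs can be covered by letting slightly longer twigs cover slightly shorter ones. A single reserved old twig starts this process.

Besides standard point-set topology, including the Hahn–Mazurkiewicz theorem, the proof uses one outside result.

**Bing–Moise theorem [B, M].** *Every Peano continuum has a compatible geodesic metric: any two points $x,y$ are joined by an isometric copy of $[0,d(x,y)]$.*

## 2. Preliminaries

Call a map *contractive* if it strictly decreases the distance between any two distinct points. The following lemma is known; see [Ka, BKNNS, MM].

**Lemma 1.** *Let $f_1,\dots,f_N$ be continuous self-maps of a compact metric space $(X,d)$ whose images cover $X$. The following are equivalent.*

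1. *They form a fractal system.*
2. *They are contractive for some compatible metric.*
3. *(Kameyama's condition.) There is a continuous surjection $\pi:\{1,\dots,N\}^{\mathbb N}\to X$ with $\pi(i\omega)=f_i(\pi(\omega))$ for all $i,\omega$.*

*Proof.* (2)⇒(1). Use the metric in (2) and fix $\varepsilon>0$. By compactness there is $\lambda<1$ such that each $f_i$ multiplies distances that are at least $\varepsilon$ by at most $\lambda$. If $f_w(x)$ and $f_w(y)$ are at distance at least $\varepsilon$, so are all intermediate pairs. Hence $\varepsilon\le\lambda^{|w|}\operatorname{diam}X$, which bounds $|w|$.

(1)⇒(2). Put $c_k=2-2^{-k}$ and
$$\rho(x,y)=\sup_w c_{|w|}\,d(f_w(x),f_w(y)),$$
including the empty word. The terms tend to zero uniformly as $|w|\to\infty$, so the supremum is attained and $\rho$ is continuous. Since $\rho\ge d$, it is a compatible metric. If $x\ne y$ and $\rho(f_i(x),f_i(y))$ is attained at a word of length $k$, then it is at most $(c_k/c_{k+1})\rho(x,y)<\rho(x,y)$.

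(1)⇔(3). Given (1), let $\pi(\omega)$ be the unique point of $\bigcap_k f_{\omega_1\cdots\omega_k}(X)$. This map satisfies (3). Given (3), the set $f_w(X)$ is the image of the cylinder of $w$, and (1) follows from uniform continuity of $\pi$. ∎

A *free interval* in $X$ is an open subset homeomorphic to $(0,1)$. Section 3 treats the main case, in which the union of the free intervals is not dense. Section 4 treats the remaining case.

## 3. The main construction

**Proposition 2.** *Let $X$ be a nondegenerate Peano continuum with a nonempty open set $W$ that contains no free interval. Then $X$ has a fractal system of two maps.*

Fix a geodesic metric $d$ on $X$, scaled so that $\operatorname{diam}X<1/10$. Open balls $B(x,r)$, closed balls $\overline B(x,r)$ and geodesics refer to $d$. So do lengths and Lipschitz conditions, unless another metric is specified.

A *polygonal path* is a finite concatenation of geodesics. A *polygonal set* is a finite union of geodesic segments and points. We will use the following fact:
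$$
\text{a polygonal set has no interior point in }W. \tag{1}
$$
Indeed, if an arc contained a nonempty open subset of $W$, that subset would contain a free interval. Also, $X$ has no isolated points. Finally, a finite union of closed nowhere dense subsets of $W$ is nowhere dense.

### 3.1. A bump with two steps

**Lemma 3.** *Let $p\in W$, let $A$ be a polygonal set containing $p$, and let $\delta>0$. There exist*

- *a compact set $K\subset (W\cap B(p,\delta))\setminus A$ and points $p',p''\in K$,*
- *a Lipschitz function $u:X\to[0,2]$ vanishing outside $K$,*
- *geodesics $\alpha$ from $p$ to $p'$ and $\beta$ from $p'$ to $p''$, both contained in $B(p,\delta)$ and of length less than $\delta$,*

*with the following properties.*

- (a) *$u=1$ near $p'$, and $u=2$ near $p''$.*
- (b) *$u$ goes monotonically from $0$ to $1$ along $\alpha$, and from $1$ to $2$ along $\beta$.*
- (c) *Every $x\in K$ is joined to $p'$ or $p''$ by a polygonal path in $K$, of length less than $\delta$, along which $u$ has total variation at most $1$.*

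*Proof.* By (1), choose $p'$ and $0<r<\delta/5$ such that
$$K:=\overline B(p',4r)\subset (W\cap B(p,\delta))\setminus A .$$
Let $\alpha$ be a geodesic from $p$ to $p'$. Choose a finite $(r/2)$-dense subset $E$ of the sphere $\Sigma=\{x:d(x,p')=2r\}$. Join each point of $E$ to $p'$ by a geodesic, called a *spoke*.

By (1) again, there is a closed ball $\overline B(p'',2s)\subset B(p',r)$, with $s>0$, that misses $\alpha$ and all the spokes. Let $\beta$ be a geodesic from $p'$ to $p''$. It lies in $B(p',r)$.

With $\chi(t)=\min\{1,\max\{0,t\}\}$, define
$$
u_1(x)=\chi\Big(4-\frac{d(x,p')}{r}\Big),\qquad
u_2(x)=\chi\Big(2-\frac{d(x,p'')}{s}\Big),\qquad u=u_1+u_2 .
$$
Property (a) is immediate. Along $\alpha$, the function $u_1$ is monotone and $u_2=0$. Along $\beta$, we have $u_1=1$ and $u_2$ is monotone. This gives (b).

For (c), suppose first that $d(x,p')<2r$. Take a geodesic from $x$ to $p''$. It has length less than $3r$, and each of its points $z$ satisfies
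$$2d(z,p')\le d(x,p')+d(x,p'')+d(p'',p')<6r.$$
So it lies in $K$, and along it $u_1=1$ and $u_2$ is monotone.

Now suppose that $2r\le d(x,p')\le4r$. Follow a geodesic towards $p'$ until it reaches $\Sigma$. Then follow a geodesic of length at most $r/2$ to a point of $E$, and finally follow its spoke to $p'$. This path lies in $K$, has length less than $5r$, and $u_2$ vanishes on it. The function $u_1$ is monotone on the first piece and equals $1$ on the other two. ∎

### 3.2. The inductive statement

We build finite trees in the Banach space $\ell^1$, starting from the single vertex $0$. To *attach a twig* of half-length $a_\tau>0$ at an existing vertex $v$ means to add the segment
$$\tau=v+[0,2a_\tau]\,e_\tau ,$$
where $e_\tau$ is a coordinate vector not used before. We call $v$ the *base* of $\tau$. The midpoint and the tip of $\tau$ become vertices.

The $e_\tau$-coordinate varies only along $\tau$. Hence the arc between two points $s,t$ of such a tree runs along $\tau$ for length exactly $|s_\tau-t_\tau|$.

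Put $\varepsilon_n=(3/4)^n$. At stage $n$ we will have a finite tree $T_n$ and the following data.

**(I1)** There is a Lipschitz map $h_n:X\to T_n$. For each vertex $v$ there is a *marked point* $p_v\in W$ such that $h_n=v$ on a neighbourhood of $p_v$.

In particular, the marked points are distinct. Also $h_n$ is onto, since its image is connected and contains all vertices. Define the metric
$$D_n(x,y)=d(x,y)+\|h_n(x)-h_n(y)\| .$$
The $D_n$-length of a path $\gamma$ is
$$L_n(\gamma)=\operatorname{length}_d(\gamma)+\operatorname{length}(h_n\circ\gamma).$$

**(I2)** There is a *reserved twig* $\sigma_n$ based at $0$, with $a_{\sigma_n}>0.7\,\varepsilon_n$, and with nothing attached at its midpoint or tip. There are maps
$$g_1:(T_n\setminus\sigma_n)\cup\{0\}\to X,\qquad g_2:T_n\to X,$$
whose images are polygonal sets, and $g_1(0)=p_0$. On each twig in its domain, $g_i$ has Lipschitz constant less than $1$ as a map into $(X,D_n)$.

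A *port* is a pair $(v,i)\neq(0,1)$, where $v$ is a vertex in the domain of $g_i$. Its *value* is $g_i(v)$.

**(I3)** The vertices are linearly ordered, with $0$ first. For each vertex $v\ne0$ there is a port $(s(v),i(v))$ with value $p_v$, such that $s(v)$ precedes $v$.

**(I4)** Every point of $X$ is joined to the value of some port by a polygonal path $\gamma$ with $L_n(\gamma)<\varepsilon_n$.

Consecutive stages will be related as follows.

**(I5)** We have $T_n\subset T_{n+1}$, and the maps $g_i$ of stage $n+1$ extend those of stage $n$. Moreover $\|h_{n+1}-h_n\|_\infty\le2\varepsilon_{n+1}$, and $h_{n+1}=h_n$ on the stage-$n$ images of $g_1$ and $g_2$.

### 3.3. Stage zero

Choose $p_0\in W$ and apply Lemma 3 with $p=p_0$, $A=\{p_0\}$ and $\delta=1/10$. Let $T_0=\sigma_0$ be a single twig of half-length $3/4$, with midpoint $v'$ and tip $v''$. Put
$$h_0=\tfrac34\,u\,e_{\sigma_0},\qquad p_{v'}=p',\qquad p_{v''}=p''.$$
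Then (I1) holds.

Set $g_1(0)=p_0$. Let $g_2$ traverse $\beta$ backwards at constant $D_0$-speed, using the whole twig. Since $L_0(\beta)<\frac1{10}+\frac34<\frac32$, condition (I2) holds.

We have $g_2(0)=p_{v''}$ and $g_2(v'')=p_{v'}$. So (I3) holds for the order $0,v'',v'$.

Given $x\in X$, follow a geodesic towards $p'$ until it first meets $K$, and then use Lemma 3(c). The resulting path has $L_0<\frac1{10}+\frac1{10}+\frac34<1$. This gives (I4).

### 3.4. The inductive step

Suppose stage $n$ has been constructed. Call its vertices *old*, and list them in order as $v_0=0,v_1,\dots,v_m$.

**Step 1: choose points to be reached.** Since $h_n$ is Lipschitz and $X$ is compact, there are points $z_1,\dots,z_R$ such that
$$
\text{every }x\in X\text{ is joined to some }z_t\text{ by a geodesic with }L_n<\varepsilon_{n+1}/10. \tag{2}
$$
By (I4), choose for each $t$ a port $(w_t,j_t)$ and a polygonal path $\gamma_t$ from $g_{j_t}(w_t)$ to $z_t$, with $L_n(\gamma_t)<\varepsilon_n$.

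**Step 2: enlarge the tree.** Put $M(v_j)=(m+1-j)R$. By (I3),
$$
M(v)\le M(s(v))-R\qquad\text{for every old }v\ne0. \tag{3}
$$
At each old vertex $v$, attach new twigs $\tau(v,k)$ for $1\le k\le M(v)$. Order the new twigs lexicographically, first by $v$ and then by $k$. Give them half-lengths that are strictly decreasing in this order and satisfy
$$0.7\,\varepsilon_{n+1}<a_\tau<0.8\,\varepsilon_{n+1}.$$
This defines $T_{n+1}$. Reserve the twig $\sigma_{n+1}=\tau(0,M(0))$.

Since $\varepsilon_{n+1}=\frac34\varepsilon_n$, every new twig satisfies
$$
2a_\tau>\varepsilon_n\qquad\text{and}\qquad a_\tau<a_{\sigma_n}. \tag{4}
$$
The half-lengths of $\sigma_n$ and of the new twigs are thus all distinct. Choose $0<\delta<\varepsilon_{n+1}/10$ smaller than the gap between any two of them.

**Step 3: realize the new twigs in $X$.** Process the new twigs one at a time. For a twig $\tau$ based at $v$, apply Lemma 3 at $p=p_v$, taking $A$ to be the union of:

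- the old marked points and the stage-$n$ images of $g_1,g_2$;
- the paths $\gamma_1,\dots,\gamma_R$;
- the geodesics $\alpha,\beta$ obtained for previously processed new twigs.

Use a radius $\delta_\tau\le\delta$ so small that $h_n=v$ on $B(p_v,\delta_\tau)$, and this ball misses the sets $K$ of previously processed new twigs. This is possible because those finitely many compact sets avoid $p_v$.

Denote the resulting objects by $K_\tau,u_\tau,\alpha_\tau,\beta_\tau,p'_\tau,p''_\tau$. Take $p'_\tau$ and $p''_\tau$ as the marked points of the midpoint and tip of $\tau$.

The sets $K_\tau$ of the new twigs are pairwise disjoint. Moreover, $\alpha_\tau$ and $\beta_\tau$ miss $K_{\tau'}$ for every other new twig $\tau'$. For $\tau'$ processed earlier, this follows from the choice of radius. For $\tau'$ processed later, it follows from the choice of $A$.

Define
$$h_{n+1}=h_n+\sum_{\tau\text{ new}}a_\tau u_\tau e_\tau .$$
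This map is Lipschitz. On $K_\tau$ it equals $v+a_\tau u_\tau e_\tau\in\tau$, where $v$ is the base of $\tau$. Outside these sets it equals $h_n$. So (I1) holds, as do the assertions about $h_{n+1}$ in (I5). In particular, the existing parts of $g_1,g_2$ keep their Lipschitz constants when $D_n$ is replaced by $D_{n+1}$.

The avoidance properties and Lemma 3(b) also give
$$
L_{n+1}(\gamma_t)<\varepsilon_n,\qquad
L_{n+1}(\alpha_\tau)<a_\tau+\delta,\qquad
L_{n+1}(\beta_\tau)<a_\tau+\delta . \tag{5}
$$

**Step 4: extend $g_1$ and $g_2$.** For a new twig $\tau$, the instruction
$$g_i:\ \tau^*\rightsquigarrow\tau$$
means that $g_i$ traverses $\alpha_\tau$ on the first half of the twig $\tau^*$ and $\beta_\tau$ on the second half, each at constant $D_{n+1}$-speed. It then sends the base, midpoint and tip of $\tau^*$ to the marked points of the base, midpoint and tip of $\tau$.

Make the following assignments.

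- **(A)** $g_1:\sigma_n\rightsquigarrow\tau(0,1)$, and $g_1:\tau(0,k)\rightsquigarrow\tau(0,k+1)$ for $1\le k<M(0)$.
- **(B)** $g_{i(v)}:\tau(s(v),k)\rightsquigarrow\tau(v,k)$ for each old $v\ne0$ and $1\le k\le M(v)$.
- **(C)** For $1\le t\le R$, the map $g_{j_t}$ traverses $\gamma_t$ at constant $D_{n+1}$-speed on the twig $\tau(w_t,M(w_t)-R+t)$.
- **(D)** Leave $g_1$ undefined on $\sigma_{n+1}\setminus\{0\}$. In every other case where $g_i$ is not yet assigned on a new twig, make it constant there, equal to its value at the base.

In (D), the value at the base exists because, after (A), both maps are defined on all of $T_n$.

*The assignments agree with the existing values at the bases.* This follows from $g_1(0)=p_0$ in (A), from (I3) in (B), and from the choice of $\gamma_t$ in (C).

*No map is assigned twice on the same twig.* Rule (A) concerns the pair $(0,1)$, which is not a port, while (B) and (C) concern ports. In (B), distinct vertices use distinct ports, because their marked points are distinct. At a given port $(w,i)$, rule (B) uses only indices at most $M(w)-R$, by (3). Rule (C) uses distinct indices greater than $M(w)-R$.

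**Step 5: verify the remaining conditions.**

*Condition (I2).* In each instruction $\tau^*\rightsquigarrow\tau$, the twig $\tau^*$ is either $\sigma_n$ or a new twig preceding $\tau$. Thus $a_{\tau^*}>a_\tau+\delta$. By (5), the Lipschitz constant on $\tau^*$ is less than $1$. The same holds in (C), by (4) and (5), and trivially in (D). The images remain polygonal sets, and $\sigma_{n+1}$ has the required properties.

*Condition (I3).* Put the new vertices after the old ones, in the order of their twigs, with each midpoint before its tip. Every new twig $\tau$ is the target of an instruction $\tau^*\rightsquigarrow\tau$ in (A) or (B). The midpoint and tip of $\tau^*$ precede those of $\tau$, and they supply the required ports. Old ports remain ports.

*Condition (I4).* Each $z_t$ is now the value of a port, by (C). So are $p'_\tau$ and $p''_\tau$ for every new twig $\tau$.

Given $x\in X$, take the geodesic in (2). If it misses all the new sets $K_\tau$, its $L_{n+1}$-length equals its $L_n$-length, and we are done.

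Otherwise, stop it at the first point $y$ lying in one of these sets, say $K_\tau$. Either this initial path is constant, or all the new bump functions vanish on it, including at $y$ by continuity. So it has $L_{n+1}<\varepsilon_{n+1}/10$. Continue from $y$ to $p'_\tau$ or $p''_\tau$ by Lemma 3(c). On $K_\tau$, the map $h_n$ is constant and the other new bump functions vanish. The total $L_{n+1}$-length is therefore less than
$$\frac{\varepsilon_{n+1}}{10}+\delta+a_\tau<\varepsilon_{n+1}.$$

This completes the induction.

### 3.5. Passing to the limit

By (I5), the maps $h_n$ converge uniformly to a continuous map $h:X\to\ell^1$. Put $T_\infty=\bigcup_nT_n$ and $T=\overline{T_\infty}$.

We claim that $h(X)=T$. Clearly $h(X)\subset T$. Conversely, each point of $T_\infty$ belongs to $h_n(X)$ for all large $n$, so it has distance zero from the compact set $h(X)$. This proves the claim.

Define
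$$D(x,y)=d(x,y)+\|h(x)-h(y)\| .$$
Since $h$ is continuous, $D$ is a compatible metric on $X$.

Both $g_1$ and $g_2$ are now defined on all of $T_\infty$. By (I5), $h=h_n$ on their stage-$n$ images, and so $D=D_n$ there. Thus for each twig $\tau$ there is $\lambda_\tau<1$ such that both maps are $\lambda_\tau$-Lipschitz from $\tau$ to $(X,D)$. Summing along the arc between $s,t\in T_\infty$ gives
$$
D(g_i(s),g_i(t))\le\sum_\tau\lambda_\tau\,|s_\tau-t_\tau| . \tag{6}
$$
In particular, $g_i$ is $1$-Lipschitz, and it extends continuously to $T$. Both sides of (6) are continuous, so (6) holds on $T$. Distinct points of $T$ differ in some coordinate $\tau$. Therefore
$$
D(g_i(s),g_i(t))<\|s-t\|\qquad\text{for distinct }s,t\in T. \tag{7}
$$

Set $f_i=g_i\circ h$, and let $x\ne y$. If $h(x)=h(y)$, then $f_i(x)=f_i(y)$. Otherwise (7) gives
$$D(f_i(x),f_i(y))<\|h(x)-h(y)\|\le D(x,y).$$
So $f_1$ and $f_2$ are contractive.

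Finally, $f_1(X)\cup f_2(X)=g_1(T)\cup g_2(T)$ is compact and contains the values of all ports. By (I4), it is $\varepsilon_n$-dense in $(X,d)$ for every $n$. Hence it equals $X$. Lemma 1 now proves Proposition 2. ∎

## 4. Continua in which free intervals are dense

**Proposition 4.** *Let $X$ be a Peano continuum in which the union of the free intervals is dense. If $X$ is not a circle, it has a fractal system of two maps.*

*Proof.* We use the following observation. Suppose that $h:X\to G$ is a continuous surjection onto a compact metric space, and that $g_1,g_2:G\to X$ are continuous maps whose images cover $X$. If both maps $h\circ g_i$ have Lipschitz constant less than $1$, then the maps $f_i=g_i\circ h$ form a fractal system. This follows from
$$f_{i_1\cdots i_k}=g_{i_1}\circ(hg_{i_2})\circ\cdots\circ(hg_{i_k})\circ h$$
and uniform continuity of $g_1,g_2$.

Call a nondegenerate compact subinterval $I$ of a free interval an *edge*. Write $I^\circ$ for $I$ without its endpoints. The space $X\setminus I^\circ$ is compact and locally connected. Each of its components contains an endpoint of $I$, since otherwise that component would be open and closed in $X$. So there are one or two components, each a Peano continuum. Call $I$ *separating* if there are two.

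By the Hahn–Mazurkiewicz theorem, a Peano continuum is the image of a path with any prescribed endpoints in it.

**Case 1: some edge $I$ is separating.** This case also falls under [KV]. Identify $I$ with $[0,1]$, and let $P\ni0$ and $Q\ni1$ be the components of $X\setminus I^\circ$. Let $h:X\to[0,1]$ be the identity on $I$, with $h(P)=\{0\}$ and $h(Q)=\{1\}$.

On $[0,\frac14]$, let $g_1$ be a loop at $0$ with image $P$. On $[\frac14,1]$, let it run linearly in $I$ from $0$ to $\frac12$. Define $g_2$ in the same way, using a loop at $1$ with image $Q$ and then running from $1$ to $\frac12$. The images cover $X$, and both maps $hg_i$ are $\frac23$-Lipschitz.

**Case 2: no edge is separating.** Choose an edge $I$ and an arc $A\subset X\setminus I^\circ$ joining its endpoints. Then $A\cup I$ is a circle, so its complement is nonempty and open. By density, the complement contains an edge $J$.

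The set $Z=X\setminus(I^\circ\cup J^\circ)$ is a Peano continuum. Indeed, $X\setminus J^\circ$ is a Peano continuum having $I$ as an edge, and $A\subset Z$ joins the two endpoints of $I$.

Identify $I$ with $[0,20]$, and give $J$ length $10$. Let $h:X\to G=X/Z$ be the quotient map. Then $G$ is a figure eight with circles of lengths $20$ and $10$, and we give it the path metric. A map $G\to X$ is a pair of loops with a common base point. We call them the long loop and the short loop.

Define $g_1$, based at $12\in I$, as follows.

- The long loop runs $12\to3\to12$ in $I$.
- The short loop runs $12\to16\to12$ in $I$.

Define $g_2$, based at $0\in I$, as follows.

- The long loop travels through all of $Z$ to an endpoint of $J$, crosses $J$, and travels in $Z$ to $20\in I$. It then runs $20\to16\to20$ and returns to $0$ within $Z$.
- The short loop runs $0\to3\to0$ in $I$.

These loops cover $X$. After composition with $h$, both long loops have length $18$ and both short loops have length at most $8$. Parametrize the runs in $I$ and $J$ at speed $19/20$. This leaves positive time on each circle of $G$, which we spend on the paths in $Z$, or at rest. Both maps $hg_i$ are then $\frac{19}{20}$-Lipschitz. ∎

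## 5. The circle

On $S=\mathbb R/\mathbb Z$, the maps
$$x\mapsto \frac j3+\frac23\operatorname{dist}(x,\mathbb Z),\qquad j=0,1,2,$$
are $\frac23$-Lipschitz and their images cover $S$. So three maps suffice.

**Proposition 5.** *The circle has no fractal system of two maps.*

*Proof.* Suppose $(f_1,f_2)$ is one. By Lemma 1, choose a compatible metric for which both maps are $1$-Lipschitz. We will find a nonempty finite set invariant under both maps.

**Step 1: a substitute for length.** We use normalized covering numbers, as in the construction of Haar measure. For $E\subset S$ and $0<\varepsilon<\operatorname{diam}S$, let $n_\varepsilon(E)$ be the least number of closed arcs or points, each of diameter at most $\varepsilon$, needed to cover $E$. This function is finite, monotone and subadditive. It satisfies $n_\varepsilon(f_i(E))\le n_\varepsilon(E)$. Also, $n_\varepsilon(S)\to\infty$ as $\varepsilon\to0$.

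If $I_1,\dots,I_k\subset E$ are arcs with disjoint interiors, then
$$\sum_j n_\varepsilon(I_j)\le n_\varepsilon(E)+4k^2 .$$
To see this, take a minimal cover of $E$. No point lies in three of its members, since among three arcs with a common point one is contained in the union of the other two. So at most $4k$ members contain an endpoint of some $I_j$. Each remaining member meets at most one $I_j$.

Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$, and put
$$\Lambda(E)=\lim_{m\to\mathcal U}\frac{n_{1/m}(E)}{n_{1/m}(S)} .$$
Then $\Lambda$ is monotone, finitely subadditive and zero on points. It satisfies
$$
\Lambda(S)=1,\qquad \Lambda(f_i(E))\le\Lambda(E),\qquad \sum_j\Lambda(I_j)\le\Lambda(E) \tag{8}
$$
for arcs $I_j\subset E$ with disjoint interiors.

**Step 2: each map preserves $\Lambda$ on two complementary arcs.** Neither $f_i$ is onto, because its iterated images shrink. Since the sets $A_i=f_i(S)$ cover $S$, both are nondegenerate arcs.

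Let $C_i$ consist of one $f_i$-preimage of each endpoint of $A_i$. These two points divide $S$ into arcs $P_i$ and $Q_i$, each mapped onto $A_i$. By (8),
$$2\Lambda(A_i)\le\Lambda(P_i)+\Lambda(Q_i)\le1\le\Lambda(A_1)+\Lambda(A_2).$$
Hence $\Lambda(A_i)=\Lambda(P_i)=\Lambda(Q_i)=\frac12$.

For an arc $I\subset P_i$, write $P_i$ as a union of consecutive, possibly degenerate, arcs $I_-,I,I_+$. Then
$$
\tfrac12\le\Lambda(f_i(I_-))+\Lambda(f_i(I))+\Lambda(f_i(I_+))
\le\Lambda(I_-)+\Lambda(I)+\Lambda(I_+)\le\tfrac12 .
$$
Equality must hold term by term. The same argument applies to $Q_i$, so
$$
\Lambda(f_i(I))=\Lambda(I)\qquad\text{for every arc $I$ contained in $P_i$ or in $Q_i$}. \tag{9}
$$
The set $C_i$ cuts an arbitrary arc into at most three such arcs. Thus
$$
\Lambda(f_i(I))\ge\Lambda(I)/3\qquad\text{for every arc }I. \tag{10}
$$

Define
$$\mu(x)=\inf\{\Lambda(U):U\text{ is a neighbourhood of }x\}.$$
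By (8), the sum of $\mu$ over any finite set is at most $1$. Continuity of $f_i$, together with (9) and (10), gives
$$
\mu(f_i(x))\ge\mu(x)\quad(x\notin C_i),\qquad
\mu(f_i(x))\ge\mu(x)/3\quad(x\in C_i). \tag{11}
$$

**Step 3: $\mu$ is positive somewhere.** The sets $J_k=f_1^k(S)$, for $k\ge1$, decrease to a fixed point $p$ of $f_1$. By (10), they are arcs with $\Lambda(J_k)>0$.

For large $k$, the arc $J_k$ lies in $P_1$ or in $Q_1$. This is clear if $p\notin C_1$. If $p\in C_1$, then $p=f_1(p)$ is an endpoint of $A_1$, and hence of $J_k\subset A_1$. For large $k$, the arc $J_k$ misses the other point of $C_1$, and the assertion follows.

By (9), the positive sequence $\Lambda(J_k)$ is eventually constant. Every neighbourhood of $p$ contains $J_k$ for large $k$, so $\mu(p)>0$.

**Step 4: the contradiction.** Choose $0<\eta\le\mu(p)$ such that $\eta\le\mu(c)/3$ for every $c\in C_1\cup C_2$ with $\mu(c)>0$. The set
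$$F=\{x:\mu(x)\ge\eta\}$$
is finite and nonempty. By (11), it is invariant under both maps.

Consequently every set $f_w(S)$ meets $F$. For words of a given length these sets cover $S$, and their diameters tend to zero as the length grows. So the finite set $F$ is dense in $S$, a contradiction. ∎

Propositions 2 and 4, with Lemma 1, prove part 1 of the Theorem. This section proves part 2.

## 6. Proof of the Corollary

**(a)⇒(b).** This follows from the Theorem and Lemma 1. The one-point space is trivial.

**(b)⇒(a).** This is Hata's argument. As a Hausdorff continuous image of a compact metrizable space, $X$ is metrizable. By Lemma 1 it has a fractal system. For $x\in X$, the union of the sets $f_w(X)$ with $|w|=k$ that contain $x$ is a connected neighbourhood of $x$. Its diameter tends to zero as $k\to\infty$. Since this holds at every point, $X$ is locally connected.

**(c)⇒(b).** By [CGIS, Sections 4 and 6], the limit space of a fully injective scheme with finite alphabet is a Kameyama self-similar set.

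**(b)⇒(c).** We use the notation of [CGIS]. Take the tautological scheme with $Y=\{1,\dots,N\}$, with $X_0=X_1=X$, with $\varphi=\mathrm{id}$, and with projection $(i,x)\mapsto f_i(x)$. Every approximating space $X_n$ is then identified with $X$, and the cell of a word $w$ is $f_w(X)$. The address set $\Gamma_n(x)$ is therefore the fibre over $x$ of the coding map in Lemma 1. The quotient $X_\infty$ of $Y^{\mathbb N}$ by these fibres is $X$, and each map $\varphi_{\infty,n}$ is the identity. So the scheme is fully injective and has limit space $X$. ∎
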